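\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mA}{\mathsf{A}}
\newcommand{\mB}{\mathsf{B}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
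\newtheorem*{theoremA}{Theorem A}
\newtheorem*{remarks}{Remarks}

\title[Sifting for the least prime in an ideal class]{Sifting for the least prime \\ in an ideal class of a number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a number field of degree $n$ and absolute discriminant $D$. We show that every ideal class of $K$ contains a prime of degree one and norm $O_n(D^{9/7})$, and that every primitive positive definite binary quadratic form of discriminant $d$ represents a prime $p\ll|d|^{9/7}$. No exponent below $1$ is possible. We give corresponding bounds for indefinite forms, for ray classes and in the Chebotarev density theorem. The proof combines a sieve and a sharp mean value theorem for class group characters, valid in every degree, with the recent zero-free half-plane for Dedekind zeta functions. Any fixed half-plane suffices, however narrow.
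\end{abstract}

\maketitle

\section{Introduction}

Linnik \cite{linnik} proved that every reduced residue class modulo $q$ contains a prime $p\ll q^L$, with $L$ absolute. Refinements of his method by Heath-Brown \cite{hb} and Xylouris \cite{xyl} reached $L=5$, while the generalized Riemann hypothesis permits any $L>2$.

Over a number field the question is interesting even without a modulus. Let $K$ have degree $n$ and absolute discriminant $D$. For an ideal class $\mc{C}$, let $p(K,\mc{C})$ be the least norm of a prime of degree one in $\mc{C}$. The generalized Riemann hypothesis gives (see \cite{bs})
\begin{equation}
\label{grh}
p(K,\mc{C})\;\ll_{n,\eps}\;D^{1+\eps}.
\end{equation}
This exponent is best possible. Indeed, an integer of prime norm in an imaginary quadratic field is irrational, so its norm is at least $D/4$.

Unconditional results have stayed far from \eqref{grh}. Polynomial bounds go back to Fogels \cite{fogels} and Weiss \cite{weiss}. Thorner and Zaman \cite{tz} obtained the exponent $694$, and for imaginary quadratic fields Zaman \cite{zaman} obtained $455$. These works rest on log-free zero-density estimates and on the repulsion of zeros. Gaudet \cite{gaudet}, building on Friedlander and Iwaniec \cite{fi}, showed that for imaginary quadratic fields of prime discriminant a sieve can replace both tools, again with a large exponent.

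Much more has recently become known about the zeros. The preprint \cite{openai} shows that Dirichlet $L$-functions, and finite order Hecke $L$-functions over $\Q(\sqrt{-3})$, do not vanish for $\Re s>7/8$. For general fields we have the following result of Cureton and Thorner \cite{ct}, which is accompanied by a formalization in Lean. See also \cite{fsw} and the subsequent work of Liu \cite{liu}.

\begin{theoremA}
The Dedekind zeta function of a number field has no zero with $\Re s>1-1/6000$.
\end{theoremA}

Inserting a zero-free half-plane $\Re s>1-\delta$ into the explicit formula, as in \cite{fsw}, bounds $p(K,\mc{C})$ by $D^{1/(2\delta)+\eps}$. The exponent is $3000$ for Theorem A, and it is still $4$ for $\delta=1/8$. We show that a sieve makes far better use of the same information, and gives an exponent close to $1$ no matter how small $\delta$ is.

\begin{theorem}
\label{main}
For every number field $K$ of degree $n$ and every ideal class $\mc{C}$,
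\[
p(K,\mc{C})\;\ll_n\;D^{9/7}.
\]
More generally, every narrow ray class modulo an ideal $\mf{q}$ contains a prime $\mf{p}$ of degree one with $\N\mf{p}\ll_n D^{9/7}(\N\mf{q})^{18/7}$.
\end{theorem}

For quadratic forms we get the same exponent whether or not the discriminant is fundamental.

\begin{theorem}
\label{forms}
Every primitive integral binary quadratic form of nonsquare discriminant $d$, other than a negative definite one, represents a prime $p\nmid d$ with $p\ll|d|^{9/7}$. The implied constant is absolute.
\end{theorem}

\begin{theorem}
\label{cheb}
Let $L/F$ be a Galois extension of number fields, let $C$ be a conjugacy class of its Galois group, and let $A$ be an abelian subgroup that meets $C$. Suppose that $K=L^A$ has degree $n$ and absolute discriminant $D$, and let $Q$ be the largest norm of the conductor of a character of $A$. Then there is a prime $\mf{p}$ of $F$, of degree one and unramified in $L$, whose Frobenius class is $C$ and for which
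\[
\N\mf{p}\;\ll_n\;D^{9/7}Q^{18/7}.
\]
\end{theorem}

For bounded $n$, the corresponding bound in \cite[Theorem 1.1]{tz} is $D^{694}Q^{521}$.

\begin{remarks}
Theorem A is the only input that is not classical, and its constant plays no role. From a half-plane $\Re s>1-\delta$ we obtain all three theorems with $9/7$ replaced by
\[
\frac{9}{7+4\delta},
\]
and $18/7$ replaced by twice this number. The exponent is $6/5$ at $\delta=1/8$, it tends to $1$ as $\delta\to1/2$, and it is smaller than $1/(2\delta)$ for every $\delta<1/2$. We also prove that the primes of norm about $x$ are equidistributed among the ideal classes once $x\ge D^2$.

The strength of these results is in the discriminant aspect. For $K=\Q$, the half-plane and Huxley's density estimate \cite{huxley} already give the better exponent $12/5+\eps$ in the modulus. Smaller primes are also known if one asks only for some of the classes; see Sardari \cite{sardari}.

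We do not reach \eqref{grh}. The preprint \cite{erh} announces the Riemann hypothesis for Dedekind zeta functions, which would imply \eqref{grh}. We have not checked that claim, and we treat the hypothesis as open.
\end{remarks}

\section{Statement of results}

Let $\Cl(\mf{q})$ be the narrow ray class group of $K$ modulo $\mf{q}$, and let $\mc{H}$ be a quotient of it, of order $h$. We extend each character $\chi\in\wh{\mc{H}}$ by zero to the ideals that are not prime to $\mf{q}$, and put $L(s,\chi)=\sum_{\mf{a}}\chi(\mf{a})(\N\mf{a})^{-s}$. The trivial character is $\chi_0$, and the conductor of $\chi$ is $\mf{f}_\chi$. We attach a parameter $\Delta$ to $\mc{H}$ in either of two ways.

\begin{itemize}
\item[(a)] The group $\mc{H}$ is arbitrary. We choose $Q\ge1$ such that $\N\mf{f}_\chi\le Q$ for all $\chi\in\wh{\mc{H}}$ and $\N\mf{q}\le Q^2$, and we put $\Delta=D^{1/2}Q$.
\item[(b)] The field $K$ is quadratic, $\mf{q}=g\mc{O}_K$ with $g$ a positive integer, and $\mc{H}$ is the narrow ring class group of the order $\mc{O}=\Z+g\mc{O}_K$ of discriminant $d$. Its trivial class is generated by the ideals $\alpha\mc{O}_K$ with $\alpha\in\mc{O}$ prime to $g$ and of positive norm. We put $\Delta=|d|^{1/2}$.
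\end{itemize}
In both cases
\begin{equation}
\label{conductor}
D\,\N\mf{q}\;\le\;\Delta^2.
\end{equation}

Fix a smooth function $f\ge0$, not identically zero and compactly supported in $(0,\infty)$, and let $\wt{f}(s)=\int_0^\infty f(u)u^{s-1}\diff u$. For a class $\mc{C}\in\mc{H}$ we study
\[
S\;=\;\sum_{\mf{p}\in\mc{C}}f\Big(\frac{\N\mf{p}}{x}\Big).
\]
Its expected size is $X/h$, where $X=\wt{f}(1)x/\log x$.

\begin{definition}
Let $0<\delta<1/2$. Hypothesis $\mathrm{Z}(\delta)$ is the statement that no $L(s,\chi)$ with $\chi\in\wh{\mc{H}}$ vanishes in $\Re s>1-\delta$.
\end{definition}

\begin{theorem}
\label{lower}
Assume $\mathrm{Z}(\delta)$. If $x\ge\Delta^{18/(7+4\delta)}$ and $x\ge x_0(n,\delta,f)$, then
\[
S\;\ge\;\frac{1}{100}\cdot\frac{X}{h}.
\]
\end{theorem}

\begin{theorem}
\label{asymptotic}
Assume $\mathrm{Z}(\delta)$. If $x\ge\Delta^{4/(1+2\delta)}$, then $S=(1+o(1))X/h$ as $x\to\infty$, at a rate depending only on $n$, $\delta$ and $f$.
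\end{theorem}

Both theorems depend on the following mean value theorem, which needs no hypothesis on zeros.

\begin{theorem}
\label{mvt}
For $N\ge1$ and complex numbers $|c_{\mf{a}}|\le1$ we have
\[
\sum_{\chi\in\wh{\mc{H}}}\Big|\sum_{\N\mf{a}\le N}c_{\mf{a}}\chi(\mf{a})\Big|^2\;\ll_{n,\eps}\;(N\Delta)^\eps N(N+\Delta).
\]
\end{theorem}

\begin{proof}[Deduction of Theorems \ref{main}, \ref{forms} and \ref{cheb}]
Up to finitely many Euler factors, the product of the $L(s,\chi)$ is the zeta function of the class field attached to $\mc{H}$. The factors are holomorphic away from $s=1$, and none vanishes at $s=1$. Thus Theorem A gives $\mathrm{Z}(1/6000)$.

Take $f$ supported in $[1/2,1]$, and take $x$ to be the larger of $\Delta^{18/(7+4\delta)}$ and a large constant. Theorem \ref{mvt} with $N=1$ shows that $h\ll\Delta^{1+\eps}$. Hence the $O(x^{1/2})$ primes of degree at least two contribute $o(X/h)$ to $S$. By Theorem \ref{lower}, the class $\mc{C}$ contains a prime of degree one with norm $p\in[x/2,x]$. Moreover $p\nmid D\,\N\mf{q}$, by \eqref{conductor}.

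For Theorem \ref{main} we use (a) with $\mc{H}=\Cl(\mf{q})$ and $Q=\N\mf{q}$. For Theorem \ref{forms} we use (b). The proper equivalence classes of the forms in question correspond to the classes of $\mc{H}$, and a form represents the norms of the integral ideals in its class (see \cite[\S7]{cox} and its exercises).

For Theorem \ref{cheb} we use (a), with $\mf{q}$ the conductor of $L/K$ and $\mc{H}\cong A$ by the Artin map. At each prime dividing $\mf{q}$, the characters whose conductor exponent is not maximal form a proper subgroup. So the average of $\log\N\mf{f}_\chi$ is at least $\frac12\log\N\mf{q}$, and $\N\mf{q}\le Q^2$ as required. Let $\mc{C}$ correspond to an element of $A\cap C$. The prime of $F$ below the prime just found is unramified in $L$, has norm $p$, and has Frobenius class $C$.
\end{proof}

\section{Outline of the arguments}

As in \cite{gaudet}, we compare the class $\mc{C}$ with the average over all classes. Put
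\[
a_{\mf{n}}=h\,\mathbf{1}_{\mf{n}\in\mc{C}}\,f(\N\mf{n}/x),\qquad b_{\mf{n}}=\chi_0(\mf{n})f(\N\mf{n}/x),
\]
so that
\begin{equation}
\label{remainder}
r_{\mf{n}}\;:=\;a_{\mf{n}}-b_{\mf{n}}\;=\;f\Big(\frac{\N\mf{n}}{x}\Big)\sum_{\chi\ne\chi_0}\overline{\chi}(\mc{C})\chi(\mf{n}).
\end{equation}

The first step is Theorem \ref{mvt}. For the class group it says that the characters are essentially orthogonal on ideals of norm $D^{1/2}$. For imaginary quadratic fields this is elementary, and the resulting second moment of $L$-functions is known even asymptotically \cite{dfi2}. In higher degree an ideal lattice can have many short vectors, and we must control the mean square of their number. The first minimum is controlled by Hecke's unfolding, which is the usual way of studying escape of mass for torus orbits (compare \cite{elmv}). This suffices when the short vectors span at most half of the space. Otherwise we pass to the dual lattice, which belongs to the same family.

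The theorem gives two kinds of information about $r_{\mf{n}}$. The congruence sums have level of distribution $x/\Delta$, which exceeds $x^{1/2}$. Also, suppose that $\mf{n}$ splits into two factors of norm at least $\Delta$ and a further prime. Then the two factors pay for the sum over $\chi$, and the prime gives a saving. This use of three variables is taken from \cite{fi} and \cite{gaudet}. Since Theorem \ref{mvt} loses only $x^\eps$, any power saving from the prime is enough, and that is why the size of $\delta$ is immaterial.

Some ideals, such as products of three or four primes of equal size, have no such factorization. We deal with them by positivity, in the tradition of Harman's sieve \cite{harman}. The closest model is the work of Harman and Lewis \cite{hl} on Gaussian primes in narrow sectors, where the conductor is also the square of the number of characters. In place of Buchstab iterations we use a principle of Ford and Maynard \cite{fm}: a sieve weight needs the correct sign only on the factorizations that cannot be counted. Our weight is $\sum\mu(\mf{d})$ over $\mf{d}\mid\mf{n}$ with $\N\mf{d}<x^{1/2}$, with a small correction. It vanishes on products of an even number of primes. As in the treatment in \cite{fm} of the sieve problem of \cite{dfi1}, the main loss is twice the density of certain products of three primes. All the numerical estimates can be checked by hand.

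\section{Preliminaries}

\subsection{Conventions}

Outside Section \ref{sec:mvt} we assume $\mathrm{Z}(\delta)$, and we suppose that $x$ is large and
\[
\Delta\le x^\theta,\qquad\text{where }0<\theta<\tfrac12\text{ is fixed.}
\]
Implied constants may depend on $n,\delta,\theta,f$ and $\eps$, and $\eps>0$ may change from line to line. We write $u_+=\max(u,0)$. There are $O(m^\eps)$ ideals of norm $m$, and each has $O(m^\eps)$ divisors.

We list the prime ideals in a fixed order of nondecreasing norm. A \emph{segment} is a set of consecutive primes in this list. At most $n$ primes have the same norm.

\subsection{Character sums}

\begin{lemma}
\label{primes}
Let $2\le y\le x^2$ and $|t|\le x^3$. Then
\[
\sum_{\N\mf{p}\le y}\chi_0(\mf{p})=\operatorname{Li}(y)+O(y^{1-\delta}\log^2x),\qquad
\sum_{\N\mf{p}\le y}\frac{\chi(\mf{p})}{(\N\mf{p})^{it}}\ll y^{1-\delta}\log^2x\quad(\chi\ne\chi_0).
\]
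\end{lemma}

\begin{proof}
This is the standard consequence of the truncated explicit formula (see \cite[Chapter 5]{ik}), applied to $\zeta_K(s)$ and to $L(s+it,\chi^*)$, where $\chi^*$ is the primitive character inducing $\chi$. The analytic conductors are $x^{O(1)}$ by \eqref{conductor}, and the nontrivial zeros satisfy $\delta\le\Re\rho\le1-\delta$. Prime powers and primes dividing $\mf{q}$ are absorbed by the error terms.
\end{proof}

\begin{lemma}
\label{mobius}
Let $\mc{P}$ be a segment of primes of norm at most $x$. For $\chi\ne\chi_0$, $1\le y\le x$ and $|t|\le x$ we have
\[
\sum_{\substack{\N\mf{e}\le y\\ \mf{p}\mid\mf{e}\Rightarrow\mf{p}\in\mc{P}}}\mu(\mf{e})\chi(\mf{e})(\N\mf{e})^{-it}\;\ll\;x^\eps y^{1-\delta/8}.
\]
\end{lemma}

\begin{proof}
Consider $\sum_{\mf{p}\in\mc{P}}\chi(\mf{p})(\N\mf{p})^{-s}$ for $1-\delta/8\le\Re s\le2$ and $|\Im s|\le x^3$. The primes of norm at most $(\log x)^{4/\delta}$ contribute $O((\log x)^{1/2})$ trivially. The others contribute $O(1)$, by Lemma \ref{primes} and partial summation. Hence $\prod_{\mf{p}\in\mc{P}}(1-\chi(\mf{p})(\N\mf{p})^{-s})\ll x^\eps$ in this region. Apply Perron's formula truncated at height $x^2$, and move the contour to $\Re s=1-\delta/8$.
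\end{proof}

\section{A large sieve-type inequality in every degree}
\label{sec:mvt}

In this section implied constants depend only on $n$ and $\eps$.

\subsection{Short vectors in ideal lattices}

Let $\Lambda$ be a lattice of covolume $1$ in a Euclidean space of dimension $n$. We write $\Lambda^*$ for its dual, $\lambda(\Lambda)$ for the length of a shortest nonzero vector, and
\[
G(\Lambda,V)\;=\;\#\{v\in\Lambda:\;0<\|v\|^n\le V\}.
\]

\begin{lemma}
\label{lattice}
For all $V>0$,
\[
G(\Lambda,V)^2\;\ll\;(V+V^2)\big(\lambda(\Lambda)^{-n}+\lambda(\Lambda^*)^{-n}\big).
\]
\end{lemma}

\begin{proof}
We use standard facts from the geometry of numbers \cite{cassels}. Let $\lambda_1\le\dots\le\lambda_n$ be the successive minima of $\Lambda$, and put $\rho=V^{1/n}$. We may assume $\rho\ge\lambda_1$. If $j$ is the largest index with $\lambda_j\le\rho$, then
\[
G(\Lambda,V)\;\ll\;\rho^j/(\lambda_1\cdots\lambda_j).
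\]
When $2j\le n$, the square of the right side is at most $(\rho/\lambda_1)^{2j}\le V\lambda_1^{-n}$.

Suppose that $2j>n$. We have $\lambda_1\cdots\lambda_n\asymp1$ by Minkowski's second theorem, and $\lambda_n\lambda(\Lambda^*)\ll1$ by Mahler's transference theorem. Therefore
\[
G(\Lambda,V)^2\;\ll\;\rho^{2j}(\lambda_{j+1}\cdots\lambda_n)^2\;\ll\;\rho^{2j}\lambda(\Lambda^*)^{2j-2n}.
\]
Here $\rho^{2j}\le V+V^2$, and $\lambda(\Lambda^*)^{2j-n}\ll1$ because $\lambda(\Lambda^*)\ll1$.
\end{proof}

Give $K\otimes\R$ the norm $\|v\|^2=\sum_\iota|v_\iota|^2$, where $\iota$ runs over all $n$ embeddings of $K$ in the complex numbers. A fractional ideal $\mf{c}$ is then a lattice of covolume $D^{1/2}\N\mf{c}$. Let $T$ be the group of those $t\in K\otimes\R$ whose coordinates are positive and have product $1$. Fix a Haar measure on $T$ depending only on the signature of $K$. For $\alpha\in K^\times$, let $[\alpha]\in T$ have coordinates $|\iota\alpha|\,|\N\alpha|^{-1/n}$. The image of the units is a cocompact lattice in $T$; let $T_0$ be a fundamental domain for it.

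The lattices
\[
\Lambda(\mf{c},t)\;=\;(D^{1/2}\N\mf{c})^{-1/n}\,t\,\mf{c}
\]
have covolume $1$. For a nonnegative function $\Phi$ of lattices up to isometry, put
\[
\langle\Phi\rangle\;=\;\sum_{\mf{c}}\int_{T_0}\Phi(\Lambda(\mf{c},t))\diff t,
\]
where $\mf{c}$ runs over representatives of the ideal classes. Since $\Lambda(\alpha\mf{c},t)$ is isometric to $\Lambda(\mf{c},t[\alpha])$, this does not depend on the representatives or on $T_0$. If $\mf{D}$ is the different, the dual of $\Lambda(\mf{c},t)$ is the complex conjugate of $\Lambda(\mf{c}^{-1}\mf{D}^{-1},t^{-1})$. Hence
\begin{equation}
\label{duality}
\langle\Phi(\Lambda^*)\rangle\;=\;\langle\Phi(\Lambda)\rangle.
\end{equation}

\begin{lemma}
\label{averages}
For all $V>0$,
\[
\langle1\rangle\ll D^{1/2+\eps},\qquad\langle G(\Lambda,V)\rangle\ll(D^{1/2}V)^{1+\eps},\qquad\langle G(\Lambda,V)^2\rangle\ll D^{1/2+\eps}(V+V^2).
\]
\end{lemma}

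\begin{proof}
Each nonzero integral ideal is $\mf{a}=\alpha\mf{c}^{-1}$ for a unique representative $\mf{c}$ and an element $\alpha\in\mf{c}$ that is unique up to units. The vector $v\in\Lambda(\mf{c},t)$ corresponding to $\alpha$ satisfies
\[
\|v\|^n=\|t[\alpha]\|^n\,\N\mf{a}/D^{1/2}.
\]
Unfolding the sum over units, we find that $\mf{a}$ contributes
\begin{equation}
\label{unfold}
w\cdot\operatorname{vol}\{t\in T:\;\|t\|^n\le y\},\qquad y=D^{1/2}V/\N\mf{a},
\end{equation}
to $\langle G(\Lambda,V)\rangle$, where $w\ll1$ is the number of roots of unity in $K$. This quantity is zero for $y<1$, is always $O(y^\eps)$, and is $\gg1$ for $y\ge(2n)^{n/2}$. Summing over $\mf{a}$ gives the second estimate.

We have $D^{-1/2}\le\lambda(\Lambda)^n\ll1$ for all our lattices. Thus $\lambda(\Lambda)^{-n}\le2\sum_VV^{-1}G(\Lambda,V)$, where $V$ runs over $O(\log2D)$ powers of two, all of them $O(1)$. It follows that $\langle\lambda(\Lambda)^{-n}\rangle\ll D^{1/2+\eps}$. This implies the first estimate. With Lemma \ref{lattice} and \eqref{duality}, it also implies the third.
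\end{proof}

\subsection{Proof of Theorem \ref{mvt}}

Let $\nu(\mc{C})$ be the number of integral ideals in $\mc{C}$ of norm at most $N$. By orthogonality, the sum to be estimated is at most $h\sum_{\mc{C}}\nu(\mc{C})^2$.

We first treat a full ray class group $\mc{H}=\Cl(\mf{f})$, with $q=\N\mf{f}$. Choose the representatives $\mf{c}$ prime to $\mf{f}$. Let $Y$ be the set of triples consisting of a representative $\mf{c}$, a generator of the module $\mf{c}/\mf{f}\mf{c}$, and a sign at each real place. A nonzero $\alpha\in\mf{c}$ with $\alpha\mf{c}^{-1}$ prime to $\mf{f}$ determines such a triple, and the triple determines the ray class of $\alpha\mf{c}^{-1}$. The fibres of this map $Y\to\Cl(\mf{f})$ all have size $|Y|/h$, since $(\mc{O}_K/\mf{f})^\times\times\{\pm1\}^{r_1}$ maps homomorphically onto the kernel of the projection from $\Cl(\mf{f})$ to the class group. Here $r_1$ is the number of real places.

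Put $V=(2n)^{n/2}N/D^{1/2}$. For $y\in Y$ with first entry $\mf{c}$, let $G_y(t)$ be the part of $G(\Lambda(\mf{c},t),V)$ coming from elements with triple $y$. The lower bound for \eqref{unfold} gives
\[
\nu(\mc{C})\;\ll\;\sum_{y\mapsto\mc{C}}\int_{T_0}G_y(t)\diff t.
\]
Since $|Y|\operatorname{vol}(T_0)\le2^nq\langle1\rangle$, Cauchy's inequality yields
\[
h\sum_{\mc{C}}\nu(\mc{C})^2\;\ll\;D^{1/2+\eps}q\sum_{y\in Y}\int_{T_0}G_y(t)^2\diff t.
\]
Two elements with the same triple differ by an element of $\mf{f}\mf{c}$. Therefore the sum of $G_y(t)^2$ over the triples with first entry $\mf{c}$ is at most
\[
G(\Lambda(\mf{c},t),V)\big(1+G(\Lambda(\mf{f}\mf{c},t),2^nV/q)\big).
\]
The ideals $\mf{f}\mf{c}$ also represent the ideal classes. By Cauchy's inequality and Lemma \ref{averages},
\begin{align*}
\sum_{y\in Y}\int_{T_0}G_y(t)^2\diff t\;&\ll\;(ND)^\eps D^{1/2}\Big\{V+(V+V^2)^{1/2}\Big(\frac{V}{q}+\frac{V^2}{q^2}\Big)^{1/2}\Big\}\\
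&\ll\;(ND)^\eps D^{1/2}V(1+V/q).
\end{align*}
Altogether we obtain the bound $(ND)^\eps N(N+D^{1/2}q)$ for $\Cl(\mf{f})$.

In case (a), each character of $\mc{H}$ is induced from some $\Cl(\mf{f})$ with $\mf{f}\mid\mf{q}$ and $\N\mf{f}\le Q$. There are $O(Q^\eps)$ such $\mf{f}$. We apply the bound just proved to each of them, with $c_{\mf{a}}$ restricted to ideals prime to $\mf{q}$.

In case (b), if $\mf{a}$ and $\mf{b}$ lie in the same class, then $\mf{a}\overline{\mf{b}}=\alpha\mc{O}_K$ with $\alpha\in\mc{O}$, where the bar denotes Galois conjugation. So $\sum\nu(\mc{C})^2$ is at most $O(N^\eps)$ times the number of nonzero $\alpha\in\mc{O}$, modulo $\mc{O}^\times$, with $|\N\alpha|\le N^2$. For each $t\in T$ the plane lattice $t\mc{O}$ has covolume $\Delta$ and no nonzero vector of length less than $1$. It therefore has $O(N+N^2/\Delta)$ vectors of length $O(N)$. Let $R=1$ if $d<0$, and let $R\gg1$ be the regulator of $\mc{O}$ if $d>0$. Then $O(R)$ values of $t$ account for all the $\alpha$ modulo $\mc{O}^\times$. The class number formula gives $hR\ll\Delta^{1+\eps}$, which completes the proof. \qed

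\subsection{The second moment}

\begin{corollary}
\label{moment}
For real $t$ we have
\[
\sum_{\chi\ne\chi_0}|L(\tfrac12+it,\chi)|^2\;\ll\;\Delta^{1+\eps}(1+|t|)^n.
\]
\end{corollary}

\begin{proof}
We have $|L(\frac12+it,\chi)|\ll\Delta^\eps|L(\frac12+it,\chi^*)|$. Put $Z=(\Delta(1+|t|)^{n/2})^{1+\eps}$. By \eqref{conductor}, the sums in the approximate functional equation \cite[Theorem 5.3]{ik} may be cut off at $Z$. Writing their weight as a Mellin integral on the line with real part $\eps$, we get
\[
L(\tfrac12+it,\chi^*)\;\ll\;1+Z^\eps\int_{-\infty}^\infty\Big|\sum_{\N\mf{a}\le Z}\frac{\chi^*(\mf{a})}{(\N\mf{a})^{1/2+\eps+it+iv}}\Big|e^{-|v|}\diff v.
\]
Write $\mf{a}=\mf{e}\mf{b}$ with $\mf{e}\mid\mf{q}^\infty$ and $\mf{b}$ prime to $\mf{q}$. Then $\chi^*(\mf{b})=\chi(\mf{b})$ and $\sum_{\mf{e}}(\N\mf{e})^{-1/2}\ll\Delta^\eps$. Split $\N\mf{b}$ into dyadic ranges. Minkowski's inequality and Theorem \ref{mvt} now bound the second moment by $(Z\Delta)^{O(\eps)}(Z+\Delta)$.
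\end{proof}

\section{The congruence sums}

For a finite set $\mc{P}$ of primes, let $R(\mf{d},\mc{P})$ be the sum of $r_{\mf{d}\mf{m}}$ over the ideals $\mf{m}$ with no prime factor in $\mc{P}$. We write $R(\mf{d})$ when $\mc{P}$ is empty.

\begin{lemma}
\label{level}
For $1\le y\le x$ and $z\ge2$ we have
\begin{align}
\label{typeI}
\sum_{\N\mf{d}\le y}|R(\mf{d})|\;&\ll\;x^{1/2+\eps}\Delta^{1/2}(y+\Delta)^{1/2},\\
\label{squares}
\sum_{\N\mf{p}\ge z}\sum_{\mf{m}}(a_{\mf{p}^2\mf{m}}+b_{\mf{p}^2\mf{m}})\;&\ll\;x^\eps(x/z+x^{1/2}\Delta).
\end{align}
\end{lemma}

\begin{proof}
By \eqref{remainder} and Mellin inversion,
\[
R(\mf{d})\;=\;\frac{1}{2\pi i}\int_{(1/2)}\wt{f}(s)\Big(\frac{x}{\N\mf{d}}\Big)^s\sum_{\chi\ne\chi_0}\overline{\chi}(\mc{C})\chi(\mf{d})L(s,\chi)\diff s.
\]
Multiply by the sign $c_{\mf{d}}$ of $R(\mf{d})$ and sum over $\mf{d}$. On the line of integration, Theorem \ref{mvt} gives
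\[
\sum_\chi\Big|\sum_{\N\mf{d}\le y}c_{\mf{d}}\chi(\mf{d})(\N\mf{d})^{-s}\Big|^2\ll x^\eps(y+\Delta).
\]
So \eqref{typeI} follows from Cauchy's inequality and Corollary \ref{moment}. For a single $\mf{d}$ the same argument gives $R(\mf{d})\ll(x/\N\mf{d})^{1/2}\Delta^{1+\eps}$. To get \eqref{squares}, sum this over $\mf{d}=\mf{p}^2$ with $\N\mf{p}\ll x^{1/2}$, and estimate the sum of the $b_{\mf{p}^2\mf{m}}$ trivially.
\end{proof}

Next we remove the small primes while keeping a power saving. Put
\begin{equation}
\label{parameters}
\xi=\frac{1}{20}\Big(\frac12-\theta\Big),\qquad\sigma=\frac12+18\xi=1-\theta-2\xi,\qquad\eta=\frac{\delta\xi}{40},\qquad z=x^\eta.
\end{equation}

\begin{proposition}
\label{rough}
If $\mc{P}$ is an initial segment of the primes of norm less than $z$, then
\[
\sum_{\N\mf{d}\le x^\sigma}|R(\mf{d},\mc{P})|\;\ll\;x^{1-\eta}.
\]
\end{proposition}

\begin{proof}
Let $\mc{P}_{\mf{p}}$ be the set of primes preceding $\mf{p}$. For any $Y\ge1$ we have the identity underlying Harman's sieve,
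\begin{equation}
\label{harman}
R(\mf{d},\mc{P})\;=\sum_{\N\mf{e}\le Y}\mu(\mf{e})R(\mf{d}\mf{e})\;-\;\sum_{\mf{p}\in\mc{P}}\;\sum_{Y/\N\mf{p}<\N\mf{e}\le Y}\mu(\mf{e})R(\mf{d}\mf{p}\mf{e},\mc{P}_{\mf{p}}).
\end{equation}
In the first sum $\mf{e}$ is composed of primes of $\mc{P}$, and in the second it is composed of primes of $\mc{P}$ that follow $\mf{p}$. To see this, start from inclusion-exclusion. In each modulus of norm greater than $Y$, multiply the primes in decreasing order, and let $\mf{p}$ be the one that takes the norm past $Y$. Then sum over the remaining primes, which precede $\mf{p}$.

First let $x^\theta\le\N\mf{d}\le x^\sigma$. Take $Y=x^\xi$, multiply \eqref{harman} by the sign of its left side, and sum over $\mf{d}$. By \eqref{typeI}, the first term contributes $O(x^{1-\xi/2+\eps})$.

In the second term, fix $\mf{p}$ and open $R(\mf{d}\mf{p}\mf{e},\mc{P}_{\mf{p}})$ as a sum over $\mf{m}$. Split the norms of $\mf{d},\mf{e},\mf{m}$ into dyadic ranges of sizes $N_1,E,N_2$, where $N_1EN_2\asymp x/\N\mf{p}$. We have
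\[
N_1\gg\Delta,\qquad N_2\gg x^{1-\sigma-\xi-\eta}\ge\Delta,\qquad E\gg x^{\xi/2}.
\]
Insert \eqref{remainder} and separate the variables by Mellin inversion on the line $s=it$. The range $|t|>x$ is negligible. Bound the sum over $\mf{e}$ by Lemma \ref{mobius}, and the other two sums by Cauchy's inequality and Theorem \ref{mvt}. The result is $O(x^\eps N_1N_2E^{1-\delta/8})$. Summing over the ranges and over $\mf{p}$, we obtain
\begin{equation}
\label{large d}
\sum_{x^\theta\le\N\mf{d}\le x^\sigma}|R(\mf{d},\mc{P})|\;\ll\;x^{1-\delta\xi/16+\eps}\;=\;x^{1-5\eta/2+\eps},
\end{equation}
uniformly in $\mc{P}$.

For $\N\mf{d}<x^\theta$, use \eqref{harman} with $Y=x^{1/2}/\N\mf{d}$ and take absolute values. The first term is again covered by \eqref{typeI}. In the second we have $x^{1/2}<\N(\mf{d}\mf{p}\mf{e})\le x^{1/2+\eta}\le x^\sigma$. Applying \eqref{large d} to each of the $O(z)$ segments $\mc{P}_{\mf{p}}$ bounds this term by $O(x^{1-3\eta/2+\eps})$.
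\end{proof}

\section{Sums over products of primes}

Define
\begin{equation}
\label{psi}
\psi(u)\;=\;\delta(2u-1)+(\theta-u)_+.
\end{equation}

\begin{definition}
\label{good}
A vector $\beta=(\beta_1,\dots,\beta_k)$ of positive numbers is \emph{good} if there are four vectors $m^{(1)},\dots,m^{(4)}\in\Z_{\ge0}^k$, whose sum has all coordinates at most $2$, such that
\[
\sum_{1\le\ell\le4}\psi(m^{(\ell)}\cdot\beta)\;<\;0.
\]
\end{definition}

This condition is open, and it is invariant under permutation of the coordinates. By a box we mean a product of intervals.

\begin{proposition}
\label{multilinear}
Every good vector has a neighbourhood with the following property. There is $c>0$ such that for each box $\mc{I}$ in the neighbourhood,
\[
\sum_{(\log\N\mf{p}_i/\log x)_{i\le k}\in\mc{I}}r_{\mf{p}_1\cdots\mf{p}_k}\;\ll\;x^{1-c}.
\]
The implied constant may depend on the vector.
\end{proposition}

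\begin{proof}
Choose the neighbourhood and $c$ so that the sum in Definition \ref{good} is less than $-8c$ throughout. Split the norms into dyadic ranges of sizes $N_i=x^{\beta_i}$, with $\beta$ in the neighbourhood and $N_1\cdots N_k\asymp x$. By \eqref{remainder} and Mellin inversion, it suffices to bound $\sum_{\chi\ne\chi_0}\prod_i|P_i(\chi)|$ for $|t|\le x$, where $P_i(\chi)$ is the sum of $\chi(\mf{p})(\N\mf{p})^{-it}$ over the $i$th range.

By Lemma \ref{primes} we can write $|P_i(\chi)|=x^\eps N_i^{1-\delta}u_i(\chi)$ with $0\le u_i(\chi)\le1$. Let $m$ be one of the four vectors. The polynomial $\prod_iP_i^{m_i}$ has bounded coefficients and length $O(N)$, where $N=x^{m\cdot\beta}$. So Theorem \ref{mvt} gives
\[
\sum_{\chi\ne\chi_0}\prod_iu_i(\chi)^{2m_i}\;\ll\;x^\eps N^{2\delta}(1+\Delta/N)\;\ll\;x^{\delta+\psi(m\cdot\beta)+\eps}.
\]
Since $u_i\le1$ and $\sum_\ell m_i^{(\ell)}\le2$, we have
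\[
\prod_iu_i\;\le\;\prod_{1\le\ell\le4}\Big(\prod_iu_i^{2m_i^{(\ell)}}\Big)^{1/4}.
\]
H\"older's inequality now gives $\sum_{\chi\ne\chi_0}\prod_i|P_i(\chi)|\ll x^{1-\delta}x^{\delta-2c+\eps}$, as required.
\end{proof}

\section{The sieve: proofs of Theorems \ref{lower} and \ref{asymptotic}}

Put $\tau=1-2\delta$, so that $0<\tau<1$, and write
\[
\theta\;=\;\tfrac12-\tau\kappa.
\]
Theorem \ref{lower} corresponds to $\kappa=1/9$, and Theorem \ref{asymptotic} to $\kappa=1/4$. We have $\psi(u)=\max\{\delta(2u-1),\;\tau(\frac12-\kappa-u)\}$, and hence
\begin{equation}
\label{negative}
\psi(u)<0\qquad\text{for}\quad\tfrac12-\kappa<u<\tfrac12.
\end{equation}
For a set $I$ of indices we write $\beta_I=(\beta_i)_{i\in I}$ and $\beta(I)=\sum_{i\in I}\beta_i$. Let $I$ and $J$ be disjoint. Using each of their indicator vectors twice in Definition \ref{good}, we see that
\begin{equation}
\label{two sets}
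\beta\text{ is good if }\psi(\beta(I))+\psi(\beta(J))<0.
\end{equation}

\subsection{Passing to a limit}

It is convenient to work with limiting distributions of prime factors, as in Bombieri's asymptotic sieve. Take any sequence of data $(K,\mc{H},\mc{C},x)$ satisfying our hypotheses, with $x\to\infty$ and with $n,\delta,\theta,f$ fixed. It suffices to find a subsequence along which $hS/X$ tends to a limit that exceeds $1/100$ if $\kappa=1/9$, and equals $1$ if $\kappa=1/4$.

Keep the parameters \eqref{parameters}. Let $\Sigma$ be the disjoint union of the cubes $[\eta,2]^k$ for $1\le k\le2/\eta$. Define a measure $\mA_x$ on $\Sigma$ by placing the mass $a_{\mf{p}_1\cdots\mf{p}_k}/(k!X)$ at the point $(\log\N\mf{p}_i/\log x)_{i\le k}$, for each ordered tuple of primes of norm at least $z$. Define $\mB_x$ in the same way from $b_{\mf{n}}$. By \eqref{squares}, tuples with a repeated prime have total mass $o(1)$ in both measures.

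By Lemma \ref{primes} and partial summation, $\mB_x$ converges weakly to the measure
\[
\diff\mB\;=\;\frac{1}{k!}\,\frac{\diff\beta_2\cdots\diff\beta_k}{\beta_1\cdots\beta_k}\qquad\text{on}\quad\beta_1+\dots+\beta_k=1.
\]
For $k=1$ this is a unit mass at the point $(1)$. The term $\mf{d}=\mc{O}_K$ of Proposition \ref{rough} shows that $\mA_x$ has bounded total mass. So along a subsequence it converges weakly to a nonnegative measure $\mA$, which is also supported where $\sum\beta_i=1$. Along this subsequence
\[
hS/X\;\longrightarrow\;\varpi:=\mA(\{(1)\}).
\]

\begin{lemma}
\label{limit}
The measures $\mA$ and $\mB$ agree on the set of good vectors. Moreover, let $j\ge0$, and let $\phi$ be a bounded symmetric Borel function on $[\eta,2]^j$ that vanishes unless the sum of its arguments is less than $\sigma$. Then
\begin{equation}
\label{limit typeI}
\int\sum_{|I|=j}\phi(\beta_I)\diff\mA\;=\;\int\sum_{|I|=j}\phi(\beta_I)\diff\mB.
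\end{equation}
\end{lemma}

\begin{proof}
The first assertion is local. It follows from Proposition \ref{multilinear}, because a continuous function is a uniform limit of step functions.

For \eqref{limit typeI}, suppose first that $\phi$ is continuous. If $\mf{d}$ is a product of $j$ distinct primes $\mf{p}_i$ of norm at least $z$, let $c_{\mf{d}}$ be the value of $\phi$ at $(\log\N\mf{p}_i/\log x)_{i\le j}$. Otherwise let $c_{\mf{d}}=0$. Let $\mc{P}$ consist of all primes of norm less than $z$. By \eqref{squares}, the integrals against $\mA_x$ and $\mB_x$ differ by $X^{-1}\sum_{\mf{d}}c_{\mf{d}}R(\mf{d},\mc{P})+o(1)$. This tends to zero by Proposition \ref{rough}. Thus the two sides of \eqref{limit typeI} define the same finite symmetric measure on the relatively open set where the sum is less than $\sigma$. The identity for Borel $\phi$ follows.
\end{proof}

Taking $\phi$ to detect that the sum is $1/2$, we see that the vectors with some $\beta(I)=1/2$ form a null set for $\mA$ as well as for $\mB$. We discard them. Let $\mc{E}$ be the set of remaining $\beta\in\Sigma$ that have $k\ge2$ and $\sum\beta_i=1$, and that are not good.

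Suppose that $W$ is a finite sum of integrands of the kind in \eqref{limit typeI}, and that $W=1$ at the point $(1)$. Then Lemma \ref{limit} gives
\begin{equation}
\label{sieve identity}
\varpi\;=\;1+\int_{\mc{E}}W\diff\mB-\int_{\mc{E}}W\diff\mA.
\end{equation}

\subsection{The asymptotic formula}

Our basic choice of $W$ is
\[
M(\beta)\;=\sum_{\beta(I)<1/2}(-1)^{|I|}.
\]
If $k$ is even, then $M=0$, since the complementary sets give the same sum and the sum over all sets is zero.

Let $k\ge3$ be odd, and fix an index $j$ with $\beta_j$ minimal. We call an ordered pair $(I,J)$ \emph{balanced} if it is a partition of the indices other than $j$, and both $\beta(I)$ and $\beta(J)$ are less than $1/2$. Cancelling the terms $I$ and $I\cup\{j\}$ whenever both occur, we get
\begin{equation}
\label{balanced}
M(\beta)\;=\sum_{(I,J)\text{ balanced}}(-1)^{|J|}.
\end{equation}
Note that $|I|$ and $|J|$ have the same parity.

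\begin{proof}[Proof of Theorem \ref{asymptotic}]
Let $\kappa=1/4$, and let $(I,J)$ be balanced. Then $\beta(I)+\beta_j>1/2$. So $I$ is nonempty, and the minimality of $\beta_j$ gives $\beta(I)>1/4$. The same holds for $J$. By \eqref{negative} and \eqref{two sets}, $\beta$ is good. Hence $M$ vanishes on $\mc{E}$, and \eqref{sieve identity} gives $\varpi=1$.
\end{proof}

\subsection{The lower bound}

From now on $\kappa=1/9$, so that
\[
\theta=\frac{7}{18}+\frac{2\delta}{9},\qquad\sigma=\frac12+\frac{\tau}{10}.
\]
The function $M$ can now be positive on $\mc{E}$, and we must correct it. For a triple $b_1\ge b_2\ge b_3$, define $t$ by $b_1+b_2+b_3=\frac12+\tau t$. Let $\mc{R}$ be the set of such triples with
\begin{equation}
\label{region}
0<t\le b_3-\tfrac19\qquad\text{and}\qquad\min(2b_1,\;b_2+2b_3)\le\theta-2\delta b_2.
\end{equation}
On $\mc{R}$ we have $b_2>1/9$, and so
\begin{equation}
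\label{seven}
\theta-2\delta b_2\;\le\;7/18.
\end{equation}
It follows that $b_3\le7/36$ and $t\le1/12$. In particular $b_1+b_2+b_3<\sigma$.

Let $U(\beta)$ be the number of three-element sets $I$ for which $\beta_I$, arranged in decreasing order, lies in $\mc{R}$. The next two propositions are proved in the final section.

\begin{proposition}
\label{sign}
We have $M\le2U$ on $\mc{E}$.
\end{proposition}

\begin{proposition}
\label{loss}
We have $\int_{\mc{E}}(2U-M)\diff\mB<0.99$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{lower}]
Apply \eqref{sieve identity} with $W=M-2U$. Since $\mA$ is nonnegative, Proposition \ref{sign} shows that $\int_{\mc{E}}W\diff\mA\le0$. Proposition \ref{loss} then gives $\varpi>1/100$.
\end{proof}

\section{Proofs of Propositions \ref{sign} and \ref{loss}}

\subsection{The sign of the weight}

Let $\beta\in\mc{E}$, and let $I,J,\{i\}$ be any partition of the indices. By \eqref{psi} and \eqref{two sets},
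\begin{equation}
\label{three parts}
(\theta-\beta(I))_++(\theta-\beta(J))_+\;\ge\;2\delta\beta_i.
\end{equation}
If $\beta(I)\ge\theta$, this says that
\begin{equation}
\label{one long}
\beta(J)\le\theta-2\delta\beta_i,\qquad\text{or equivalently}\qquad\beta_i\ge\frac19+\frac{1/2-\beta(I)}{\tau}.
\end{equation}

\begin{lemma}
\label{structure}
Let $\beta\in\mc{E}$ with $k\ge5$ odd, and let $(I,J)$ be balanced with $\beta(I)\ge\beta(J)$. Define $t$ by $\beta(J)+\beta_j=\frac12+\tau t$. Then
\[
\beta(I)>\theta,\qquad0<t\le\beta_j-\tfrac19,\qquad\beta(J)\le\tfrac{7}{18}.
\]
In particular all coordinates exceed $1/9$, we have $k\le7$, and $1\le|J|\le3$.
\end{lemma}

\begin{proof}
If $\beta(I)\le\theta$, then \eqref{three parts} with $i=j$ gives $2\theta-1+\beta_j\ge2\delta\beta_j$. This means $\beta_j\ge2/9$, whereas $\beta_j\le1/5$. So $\beta(I)>\theta$. Since $\beta(I)=\frac12-\tau t<\frac12$, the second form of \eqref{one long} gives the bounds for $t$. The first form then gives $\beta(J)\le\theta-2\delta/9=7/18$. The last assertions follow from the minimality of $\beta_j$.
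\end{proof}

\begin{proof}[Proof of Proposition \ref{sign}]
We have $M=0$ for even $k$, and $M\le0$ for $k=3$ by \eqref{balanced}. Let $k\ge5$ be odd. In \eqref{balanced}, group $(I,J)$ with $(J,I)$, and name the sets so that $\beta(I)\ge\beta(J)$. By Lemma \ref{structure}, the group contributes $2$ if $|J|=2$ and $-2$ otherwise. It therefore suffices to show that when $|J|=2$, the coordinates $b_1\ge b_2\ge b_3=\beta_j$ indexed by $J\cup\{j\}$ form a point of $\mc{R}$.

The first condition in \eqref{region} is part of the lemma. For the second, apply Definition \ref{good} with two copies of the indicator vector of $I$, and with the vectors $(2,0,0)$ and $(0,1,2)$ supported on $J\cup\{j\}$. Since $\beta$ is not good and $\beta(I)>\theta$, we find that
\[
(\theta-2b_1)_++(\theta-b_2-2b_3)_+\;\ge\;2\delta b_2.
\]
If both terms on the left were positive, we would get
\[
\tau b_2\;\ge\;2(b_1+b_2+b_3-\theta)\;>\;2\tau/9,
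\]
contrary to $b_1+b_2\le7/18$. So one of the terms is by itself at least $2\delta b_2$, and this is the second condition in \eqref{region}.
\end{proof}

To prove Proposition \ref{loss}, we bound separately the integrals of $(-M)_+$ and $2U$ over $\mc{E}$. By Lemma \ref{structure}, the first involves only $k=3,5,7$. We will often use the fact that a product of positive coordinates takes its minimum over a polytope at a vertex.

\subsection{Three prime factors}

Order the coordinates so that $\beta_1\ge\beta_2\ge\beta_3$. Then $M=-2$ if $\beta_1<1/2$, and $M=0$ otherwise. In the first case, \eqref{negative} and \eqref{two sets} show that $\beta_2\le7/18$ on $\mc{E}$. The contribution is therefore at most
\begin{multline*}
2\int_{1/4}^{7/18}\int_{1/2-u}^{\min(u,1-2u)}\frac{\diff w\diff u}{uw(1-u-w)}\\
=\;2\int_{1/3}^{1/2}\log\frac{v(1+v)}{(1-v)^2}\,\frac{\diff v}{v}+2\int_{1/2}^{7/11}\log\frac{1+v}{v}\,\frac{\diff v}{v},
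\end{multline*}
where we integrated over $w$ and put $v=u/(1-u)$. Both logarithms are convex functions of $\log v$, so the trapezoid rule in $\log v$ gives an upper bound. With the nodes $\frac13,\frac5{12},\frac12,\frac7{11}$, this bound is
\begin{equation}
\label{loss3}
\log\frac32\,\log\frac{85}{49}+\log\frac65\,\log3+\log\frac{14}{11}\,\log\frac{54}{7}\;<\;0.9164.
\end{equation}

\subsection{Five and seven prime factors}

Let $\beta\in\mc{E}$ have $k=5$, with $\beta_1\ge\dots\ge\beta_5$ and $M<0$. A balanced pair exists, so $\beta_1<1/2$, and $\beta_5>1/9$ by Lemma \ref{structure}. If exactly $e$ pairs of coordinates have sum greater than $1/2$, then
\[
M\;=\;1-5+(10-e)-e\;=\;6-2e.
\]
Any two of these pairs meet. So $M<0$ forces $e=4$ and $M=-2$, with $\beta_1+\beta_i>1/2$ for all $i\ge2$. The pair $(\{1\},\{2,3,4\})$ is then balanced, and Lemma \ref{structure} leaves two possibilities.

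The first is $\beta_1\le7/18$. Given $\beta_1$, the four numbers $\beta_1+\beta_i-\frac12$ are positive and have sum $3\beta_1-1$, so $\beta_1>1/3$. Also $\beta_2+\dots+\beta_5\ge11/18$, so $\beta_1\cdots\beta_5\ge\frac13\cdot9^{-3}\cdot\frac5{18}$. These vectors and their permutations have $\mB$-measure at most
\[
\frac{3\cdot9^3\cdot18}{5}\cdot\frac{1}{4!}\int_{1/3}^{7/18}\frac{(3u-1)^3}{3!}\diff u\;<\;0.00352.
\]

The second is $\beta_2+\beta_3+\beta_4\le7/18$. Then $\beta_2+\dots+\beta_5\le14/27$, so the four positive numbers $\beta_i-\frac19$ with $i\ge2$ have sum at most $2/27$. Since $\beta_1\cdots\beta_5\ge5\cdot9^{-5}$, the measure here is at most
\[
\frac{9^5}{5}\cdot\frac{1}{4!}\cdot\frac{(2/27)^4}{4!}\;<\;0.00062.
\]

Now let $k=7$ and $M\ne0$. All coordinates exceed $1/9$, so their product is at least $9^{-6}/3$. The measure of these vectors is at most
\[
3\cdot9^6\cdot\frac{1}{7!}\cdot\frac{(2/9)^6}{6!}\;<\;0.000053.
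\]
A set of six elements has $32$ subsets of odd size, so $M\ge-32$ by \eqref{balanced}. Thus $k=5$ and $k=7$ together contribute at most
\begin{equation}
\label{loss57}
2(0.00352+0.00062)+32(0.000053)\;<\;0.0100.
\end{equation}

\subsection{The correction term}

Let $\beta\in\mc{E}$, and let $I$ be counted by $U(\beta)$, with $\beta(I)=\frac12+\tau t$. By \eqref{one long}, every coordinate outside $I$ is at least $\zeta=\frac19-t$. These coordinates have sum $w=\frac12-\tau t\ge\frac5{12}$. In terms of Buchstab's function $\omega$,
\[
\sum_{i\ge1}\frac{1}{i!}\int_{\substack{u_1+\dots+u_i=w\\ u_1,\dots,u_i\ge\zeta}}\frac{\diff u_2\cdots\diff u_i}{u_1\cdots u_i}\;=\;\frac{\omega(w/\zeta)}{\zeta}.
\]
We have $\omega(u)\le0.57$ for $u\ge2$. On $[2,3]$ this follows from $u\omega(u)=1+\log(u-1)$, and it persists because $(u\omega(u))'=\omega(u-1)$. Since $w/\zeta>2$, we get
\begin{equation}
\label{U integral}
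\int_{\mc{E}}2U\diff\mB\;\le\;1.14\int_{\mc{R}}\frac{\diff b_1\diff b_2\diff b_3}{b_1b_2b_3(\frac19-t)}.
\end{equation}
We cover $\mc{R}$ by the two parts arising from the minimum in \eqref{region}.

Suppose first that $2b_1\le\theta-2\delta b_2$. Then $b_1\le7/36$ by \eqref{seven}. As the sum of the $b_i$ exceeds $1/2$, we have $b_1b_2b_3\ge(7/36)^2/9$. Use the coordinates $u=b_1-b_2$, $v=b_2-b_3$ and $t$, for which the Jacobian is $\tau/3\le1/3$. Since $b_2=\frac16+\frac13(\tau t-u+v)$, our condition reads
\[
\Big(\frac1\tau+\frac13\Big)u+\Big(\frac1\tau-\frac13\Big)v+\Big(1-\frac\tau3\Big)t\;\le\;\frac1{18}.
\]
Because $\tau\le1$, this implies $2u+v+t\le1/12$. So this part of the integral over $\mc{R}$ is at most
\[
9\Big(\frac{36}{7}\Big)^2\cdot\frac{1}{12}\int_0^{1/12}\frac{(\frac1{12}-t)^2}{\frac19-t}\diff t\;=\;\frac{3}{196}\Big(\frac32+\log4\Big)\;<\;0.0442.
\]

Suppose next that $b_2+2b_3\le\theta-2\delta b_2$. Use the nonnegative coordinates $v=b_2-b_3$, $y=b_3-\frac19-t$ and $t$, for which the Jacobian is $\tau\le1$. By \eqref{seven} we have $v+3y+3t\le1/18$. Hence the volume is at most $18^{-3}/54$, and $\frac19-t\ge\frac5{54}$. Also $b_1b_2b_3\ge9^{-2}\cdot\frac5{18}$. This part of the integral is at most
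\[
\frac{1}{54\cdot18^3}\cdot\frac{54}{5}\cdot\frac{81\cdot18}{5}\;=\;0.01.
\]

Thus \eqref{U integral} is less than $1.14\cdot0.0542<0.0618$. Combining this with \eqref{loss3} and \eqref{loss57}, we conclude that
\[
\int_{\mc{E}}(2U-M)\diff\mB\;<\;0.9164+0.0100+0.0618\;<\;0.99.
\]
This proves Proposition \ref{loss}. \qed

\begin{thebibliography}{99}

\bibitem{bs} E. Bach and J. Sorenson, \emph{Explicit bounds for primes in residue classes}, Math. Comp. 65 (1996), 1717--1735.

\bibitem{cassels} J. W. S. Cassels, \emph{An Introduction to the Geometry of Numbers}, Springer, 1959.

\bibitem{cox} D. A. Cox, \emph{Primes of the Form $x^2+ny^2$}, Wiley, 1989.

\bibitem{ct} Cureton and Thorner (investigators), \emph{Report: A quasi-Riemann hypothesis for Dedekind zeta functions}, Axiom Math, preprint, hexagon:2610.00200 (2026).

\bibitem{dfi2} W. Duke, J. Friedlander and H. Iwaniec, \emph{Class group $L$-functions}, Duke Math. J. 79 (1995), 1--56.

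\bibitem{dfi1} W. Duke, J. Friedlander and H. Iwaniec, \emph{Equidistribution of roots of a quadratic congruence to prime moduli}, Ann. of Math. 141 (1995), 423--441.

\bibitem{elmv} M. Einsiedler, E. Lindenstrauss, P. Michel and A. Venkatesh, \emph{Distribution of periodic torus orbits and Duke's theorem for cubic fields}, Ann. of Math. 173 (2011), 815--885.

\bibitem{fogels} E. Fogels, \emph{On the distribution of prime ideals}, Acta Arith. 7 (1962), 255--269.

\bibitem{fm} K. Ford and J. Maynard, \emph{On the theory of prime-producing sieves}, arXiv:2407.14368.

\bibitem{fsw} C. Frei, E. Sofos and M. Widmer, \emph{Some applications of the quasi-Riemann hypothesis to class groups and small generators of number fields}, arXiv:2610.18491.

\bibitem{fi} J. Friedlander and H. Iwaniec, \emph{Opera de Cribro}, Amer. Math. Soc., 2010, Chapter 24.

\bibitem{gaudet} L. M. Gaudet, \emph{Sifting for small split primes of an imaginary quadratic field in a given ideal class}, arXiv preprint, August 2024.

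\bibitem{harman} G. Harman, \emph{Prime-Detecting Sieves}, Princeton Univ. Press, 2007.

\bibitem{hl} G. Harman and P. Lewis, \emph{Gaussian primes in narrow sectors}, Mathematika 48 (2001), 119--135.

\bibitem{hb} D. R. Heath-Brown, \emph{Zero-free regions for Dirichlet $L$-functions, and the least prime in an arithmetic progression}, Proc. London Math. Soc. 64 (1992), 265--338.

\bibitem{huxley} M. N. Huxley, \emph{Large values of Dirichlet polynomials, III}, Acta Arith. 26 (1975), 435--444.

\bibitem{ik} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.

\bibitem{linnik} Yu. V. Linnik, \emph{On the least prime in an arithmetic progression, I, II}, Mat. Sbornik 15(57) (1944), 139--178, 347--368.

\bibitem{liu} B. Liu, \emph{Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835.

\bibitem{openai} OpenAI, \emph{The Quasi-Riemann Hypothesis: A Zero-Free Half-Plane $\Re s>7/8$}, preprint, 30 September 2026.

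\bibitem{sardari} N. T. Sardari, \emph{The least prime number represented by a binary quadratic form}, arXiv:1803.03218.

\bibitem{tz} J. Thorner and A. Zaman, \emph{An explicit bound for the least prime ideal in the Chebotarev density theorem}, Algebra Number Theory 11 (2017), 1135--1197.

\bibitem{weiss} A. Weiss, \emph{The least prime ideal}, J. Reine Angew. Math. 338 (1983), 56--94.

\bibitem{xyl} T. Xylouris, \emph{\"Uber die Nullstellen der Dirichletschen $L$-Funktionen und die kleinste Primzahl in einer arithmetischen Progression}, thesis, Bonn, 2011.

\bibitem{zaman} A. Zaman, \emph{Analytic estimates for the Chebotarev density theorem and their applications}, thesis, Toronto, 2017.

\bibitem{erh} \emph{An alternative proof of the extended Riemann hypothesis for Dedekind zeta functions}, arXiv:2612.21460.

\end{thebibliography}

\end{document}
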